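\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\bo}{\mathbf o}
\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Minimum weight fillings in dimensions three and higher}
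\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give every $d$-simplex on $n$ vertices an independent exponential weight, and consider the lightest filling of the boundary of a fixed simplex. For $d=1$ this is first passage percolation on the complete graph, analyzed by Janson, and the case $d=2$ was treated by Benjamini, Lubetzky and Peled. We solve the problem for every $d\geq3$. The minimum weight is $(\alpha_d n)^{-1/d}(\frac1d\log n+\frac32\log\log n+O_{\textsc p}(1))$, where $\alpha_d=(d+1)^{d+1}/d^d$, and the last term has a randomly shifted Gumbel limit. With high probability the optimal filling, over any field, is a stacked triangulation. We also find the asymptotic cost of filling any fixed cycle modulo $2$. The main step is an enumeration of minimal cycles according to their excess in the Lower Bound Theorem, proved using rigidity and algebraic shifting.
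\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the following mean-field version of Plateau's problem.

\begin{question}\label{q:main}
Assign independent $\mathrm{Exp}(1)$ weights to the $d$-simplices in $\binom{[n]}{d+1}$. What is the least total weight of a set of simplices that fills the boundary of $\bo=\{1,\ldots,d+1\}$, and what does the optimal filling look like?
\end{question}

For $d=1$ one is looking for the lightest path between two vertices, whose weight is $(\log n+O_{\textsc p}(1))/n$ by a theorem of Janson~\cite{Janson}. (We write $O_{\textsc p}(b_n)$ for a sequence that is tight after division by $b_n$.) For $d=2$, Benjamini, Lubetzky and Peled~\cite{BLP} showed that the optimum is a triangulated disk of weight $(\frac{256}{27}n)^{-1/2}(\frac12\log n+\frac52\log\log n+O_{\textsc p}(1))$. Their proof rests on Tutte's enumeration of planar triangulations and on the representation of $2$-cycles by surfaces. For $d\geq 3$ it is not even known whether the number of triangulated balls is exponential in the number of facets (see~\S\ref{sec:related}), and to our knowledge Question~\ref{q:main} has remained open in all these dimensions.

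We turn to the formal setting. Fix $d\geq3$. A set $S\subseteq\binom{[n]}{d+1}$ is a \emph{filling} of $\bo$ if, over some field, it is the support of a $d$-chain with boundary $\partial\bo$. Every triangulated ball with boundary $\partial\bo$ is a filling, and the support of an integral chain with this boundary contains one. Let $w(S)$ be the total weight of $S$, and let $W_n$ be the minimum of $w(S)$ over all fillings. The simplest fillings are the \emph{stacked triangulations} of $\bo$. They are obtained from $\{\bo\}$ by repeatedly replacing a simplex by the cone over its boundary, the apex being a previously unused element of $[n]$. Put
\[
\alpha=\alpha_d=\frac{(d+1)^{d+1}}{d^d}\,,\qquad \beta=\alpha^{-1/d}\sqrt{\frac{d(d+1)}{2\pi}}\,.
\]

\begin{maintheorem}\label{thm:1}
Fix $d\geq3$.
\begin{enumerate}[(i)]
\item{}[Weight] Define $Y_n$ by
\[
W_n=(\alpha n)^{-1/d}\Big(\frac1d\log n+\frac32\log\log n-\log\beta+Y_n\Big)\,.
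\]
Then $\P(Y_n>y)\to\E\exp(-Ze^y)$ for every $y\in\R$, where $Z$ is the positive random variable of mean $1$ constructed in~\S\ref{sec:brw}.
\item{}[Structure] With high probability the optimal filling is a stacked triangulation, and every inclusion-minimal filling that is not a stacked triangulation has weight at least $(2-o(1))W_n$. The optimal filling has $d^{-2}\log n+O_{\textsc p}(\sqrt{\log n})$ vertices.
\end{enumerate}
\end{maintheorem}

In particular, the answer is the same whether one minimizes over triangulated balls, over integral chains, or over chains with coefficients in any given field.

Our second result concerns other boundaries. For a $(d-1)$-cycle $z$ over $\F_2$, let $W_n(z)$ be the least weight of an $\F_2$-chain with boundary $z$, and let $\Vol(z)$ be the least number of simplices in such a chain.

\begin{maintheorem}\label{thm:2}
Fix $d\geq3$. With high probability, all $(d-1)$-cycles $z$ over $\F_2$ on the vertex set $[n]$ satisfy
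\[
W_n(z)\leq \Vol(z)\,(\alpha n)^{-1/d}\Big(\frac1d\log n+6\log\log n\Big)\,.
\]
For every fixed such $z$ we have $W_n(z)/W_n\to\Vol(z)$ in probability.
\end{maintheorem}

Here is a heuristic for Theorem~\ref{thm:1}. An inclusion-minimal filling with $s$ vertices outside $\bo$ has $N=ds+1+a$ facets for some $a\geq0$, and $a=0$ for stacked triangulations. The expected number of its labeled copies of weight at most $x(\alpha n)^{-1/d}$ is about $\alpha^{-s}(\alpha n)^{-(1+a)/d}x^N/N!$. The number of stacked shapes is of order $s^{-3/2}\alpha^s$, so together they contribute about $n^{-1/d}x^{-3/2}e^x$. This is of order $1$ at $x=\frac1d\log n+\frac32\log\log n$. Every other shape is penalized by a factor of $n^{-a/d}$.

The difficulty is that the relevant $s$ is of order $\log n$, so this penalty could be outweighed by a larger exponential growth rate of the number of shapes. The next theorem excludes that. A \emph{$d$-circuit} is an inclusion-minimal support of a nonzero $d$-cycle.

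\begin{maintheorem}\label{thm:3}
For every $d\geq3$ there is a constant $C$ such that, for all $m$ and all $a\geq0$, the number of sets that are $d$-circuits over some field, have vertex set $[m]$, and have at most $dm-(d+2)(d-1)+a$ facets is at most $m!\,\alpha^m\,m^{C(a+1)}$.
\end{maintheorem}

To prove this we split vertices until all links are rigid, and then use algebraic shifting to show that all but $O(a)$ vertices have the same kind of neighborhood as in a stacked sphere. These neighborhoods fit together into a forest of $(d+1)$-simplices with $O(a+1)$ repeated labels, which is easy to encode. Theorem~\ref{thm:3}, in a slightly more general form, also controls the second moment for stacked triangulations.

\subsection{Related works}\label{sec:related}

\subsubsection{Random weights and random complexes}
The closest earlier work is~\cite{BLP}, which proves tightness and the analog of Theorem~\ref{thm:1}(ii) for $d=2$, with disks in place of stacked triangulations, as well as a Gumbel limit for a subclass of disks. Georgakopoulos, Haslegrave and Larsson Danielsson~\cite{GHL} study the lightest \emph{spanning} sphere. Lubetzky and Peled~\cite{LP} showed that a stacked triangulation of $\bo$ appears in the Linial--Meshulam complex at density $(\alpha n)^{-1/d}$; their construction gives $W_n\leq n^{-1/d+c}$ with high probability for a small constant $c=c(d)>0$. They also used algebraic shifting to bound the redundancy of a stacked contraction in terms of its excess. We use their lemma on subsets of stacked triangulations (Lemma~\ref{lem:LP}), and their device of balanced triangulations (\S\ref{sec:general}).

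\subsubsection{Counting triangulations}
Whether there are only exponentially many triangulated $d$-spheres with $N$ facets is a well-known question~\cite{Gromov}; see~\cite{DP} for a recent account. Exponential bounds are known for special classes, such as locally constructible spheres~\cite{BZ}. Minimal $2$-cycles were counted by Dotterrer, Guth and Kahle~\cite{DGK}. Theorem~\ref{thm:3} makes no topological assumption, and gives the exact growth rate when $a=o(m/\log m)$.

\subsubsection{The Lower Bound Theorem}
Barnette~\cite{Barnette} proved that stacked polytopes minimize the face numbers of simplicial polytopes, and Kalai~\cite{Kalai87} treated manifolds, including those with stacked links, by means of rigidity. Fogelsanger~\cite{Fog} proved that minimal cycles are rigid, and Nevo~\cite{Nevo} applied this to unions of minimal cycles. Over $\F_2$, Cruickshank, Jackson and Tanigawa~\cite{CJT} determined the circuits with the fewest edges and conjectured the corresponding statement for all face numbers. We need the case of facets, and prove it along the way. The averaging over vertex orderings in~\S\ref{sec:irregular} is due to Murai~\cite{Murai}, building on Bagchi and Datta~\cite{BD}; see also~\cite{MN}. What we add to it is a uniform gap for links that are not stacked.

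\subsection{Open problems}

\begin{question}
For a fixed cycle $z$, what is the second-order term of $W_n(z)$?
\end{question}

\begin{question}
For which sequences of cycles $z_n$ of growing size does one still have $W_n(z_n)=(1+o(1))\Vol(z_n)W_n$ with high probability?
\end{question}

Section~\ref{sec:prel} collects background. Section~\ref{sec:blocks} is deterministic and proves Theorem~\ref{thm:3}. Section~\ref{sec:first} excludes fillings that are not stacked, Section~\ref{sec:stacked} completes the proof of Theorem~\ref{thm:1}, and Section~\ref{sec:general} proves Theorem~\ref{thm:2}.

\section{Preliminaries}\label{sec:prel}

Unless stated otherwise, $C$ is a constant that depends only on $d$ and may change between occurrences.

\subsection{Circuits and blocks}
We identify a pure $d$-dimensional complex with its set $K$ of facets, and an $\F_2$-chain with its support. We write $V(K)$ for the vertex set, $f_0(K)$ and $f_1(K)$ for the numbers of vertices and edges, and $\lk(v)=\{F\setminus\{v\}:v\in F\in K\}$.

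Fix a field. By basic matroid theory, being equal or lying in a common circuit contained in $K$ is an equivalence relation on $K$, and the restriction of a cycle to an equivalence class is a cycle. We call $K$ a \emph{$d$-block} if $|K|\geq2$ and there is just one class. Blocks are strongly connected: any two facets are joined by a sequence of facets in which consecutive ones share $d$ vertices. The \emph{excess} of a block is
\[
\ex(K)=|K|-df_0(K)+(d+2)(d-1)=|K|-d\big(f_0(K)-d-1\big)-2\,.
\]
If $S\neq\{\bo\}$ is an inclusion-minimal filling, then $\bo\notin S$ and $S\cup\{\bo\}$ is a circuit. A nonzero $k$-cycle has at least $k+2$ vertices and at least $k+2$ facets, and if it has exactly $k+2$ vertices then it is a multiple of the boundary of a simplex.

\subsection{Stacked complexes}
A \emph{stacked $d$-ball} is built from one $d$-simplex by repeatedly gluing a $d$-simplex with a new vertex along a boundary $(d-1)$-face. Its boundary is a \emph{stacked $(d-1)$-sphere}. A \emph{$d$-tree} is a graph built from a $d$-clique by repeatedly adding a vertex joined to a $d$-clique. Any two nonadjacent vertices of a $d$-tree are separated by a set of $d$ vertices. For $d\geq3$, a stacked $d$-ball and its boundary have the same graph. This graph is a $d$-tree, and its cliques are exactly the faces of the ball.

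A set $T\not\ni\bo$ is a stacked triangulation of $\bo$ if and only if $T\cup\{\bo\}$ is a stacked $d$-sphere. A stacked triangulation with $s$ \emph{inner} vertices (those outside $\bo$) has $ds+1$ facets. The $(d+1)s+1$ simplices that occur in its construction are its \emph{nodes}, and they form a $(d+1)$-ary tree. For a node $F$, let $T_F\subseteq T$ be the induced triangulation of $F$. The number of possible trees is the Fuss--Catalan number
\begin{equation}\label{eq:fuss}
\sC(s)=\frac1{ds+1}\binom{(d+1)s}{s}\sim\sqrt{\frac{d+1}{2\pi d^3}}\,s^{-3/2}\alpha^s\,.
\end{equation}
The series $B(\xi)=\sum_s\sC(s)\xi^s$ satisfies $B=1+\xi B^{d+1}$ and $B(1/\alpha)=(d+1)/d$.

\begin{lemma}[{\cite[Lemma~4.3]{LP}}]\label{lem:LP}
Let $T$ be a stacked triangulation of $\bo$, and suppose that $P\subsetneq T$ has $r$ vertices outside $\bo$. Then $|P|\leq dr$, with equality if and only if $P=T\setminus T_F$ for a node $F$.
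\end{lemma}

\subsection{Rigidity and algebraic shifting}
Call a graph \emph{$k$-rigid} if it is generically rigid in $\R^k$. A $k$-rigid graph on $m\geq k$ vertices has at least $km-\binom{k+1}2$ edges, and the union of two $k$-rigid graphs with $k$ common vertices is $k$-rigid. Fogelsanger~\cite{Fog} proved that for $k\geq2$ the graph of a $k$-circuit over any field is $(k+1)$-rigid (see~\cite[\S2]{Nevo} for these statements). A block is the union of the circuits through one of its facets, so we obtain the following.

\begin{theorem}\label{thm:fog}
For $k\geq2$, the graph of a $k$-block is $(k+1)$-rigid.
\end{theorem}

Kalai's symmetric algebraic shifting~\cite{Kalai02}, over $\R$, assigns to a graph $H$ on $[m]$ a graph $\Delta(H)$ on $[m]$ whose edge set is closed under replacing an endpoint by a smaller vertex. Write $\comp(\cdot)$ for the number of connected components.

\begin{theorem}\label{thm:shift}
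Let $H$ be a graph on $[m]$, where $m>d$.
\begin{enumerate}[(i)]
\item If $H$ is $d$-rigid then $\{d,m\}\in\Delta(H)$.
\item For every $j$ we have $\sum_{|U|=j}\comp(H[U])\leq\sum_{|U|=j}\comp(\Delta(H)[U])$.
\end{enumerate}
\end{theorem}

For (i) see~\cite{Lee,Kalai02}. Part (ii) is the theorem of Aramova, Herzog and Hibi~\cite{AHH} that symmetric shifting does not decrease the graded Betti numbers of the Stanley--Reisner ideal $I_H$, combined with Hochster's formula $\beta_{j-2,j}(I_H)=\sum_{|U|=j}(\comp(H[U])-1)$ for $j\geq2$.

\section{Blocks of small excess}\label{sec:blocks}

Since circuits are blocks, Theorem~\ref{thm:3} is contained in the following result.

\begin{theorem}\label{thm:blocks}
Let $d\geq3$.
\begin{enumerate}[(i)]
\item Every $d$-block has $\ex(K)\geq0$, with equality only if $K$ is a stacked sphere.
\item At most $m!\,\alpha^m m^{C(a+1)}$ complexes with vertex set $[m]$ are $d$-blocks of excess at most $a$ over some field.
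\item A $d$-block $K$ over $\F_2$ contains at most $2^{C(\ex(K)+1)}$ cycles.
\end{enumerate}
\end{theorem}

\subsection{Splitting vertices}
Call a block \emph{normal} if the link of every vertex is a block.

\begin{lemma}\label{lem:split}
Let $d\geq2$. For every $d$-block $K$ there are a normal $d$-block $\tilde K$ and a map $\pi:V(\tilde K)\to V(K)$ that induces a bijection on facets and on $d$-cycles. In particular, $\ex(\tilde K)=\ex(K)-d(f_0(\tilde K)-f_0(K))$.
\end{lemma}

\begin{proof}
Let $v$ be a vertex, and let $L_1,\ldots,L_k$ be the equivalence classes of $\lk(v)$. Write a chain on $K$ as $z=z_0+\sum_i v*z_i$, where $z_0$ avoids $v$ and $z_i$ is supported on $L_i$. Then $z$ is a cycle if and only if
\begin{equation}\label{eq:cycle}
\partial z_1=\cdots=\partial z_k=0\quad\text{and}\quad\partial z_0+z_1+\cdots+z_k=0\,.
\end{equation}
Every facet of $K$ lies in a cycle, so each $L_i$ is a block. If $k>1$, replace $v$ by new vertices $v_1,\ldots,v_k$ with links $L_1,\ldots,L_k$. The chain $z_0+\sum_iv_i*z_i$ is a cycle precisely when~\eqref{eq:cycle} holds, so the new complex has the same cycles and is a block. Repeating this operation increases $f_0$ and preserves $|K|$, so the process ends in a normal block.
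\end{proof}

For a $d$-block with $d\geq2$, put $g(K)=f_1(K)-(d+1)f_0(K)+\binom{d+2}2$. By Theorem~\ref{thm:fog}, $g(K)\geq0$. We can now carry out the standard reduction of the Lower Bound Theorem to vertex links.

\begin{lemma}\label{lem:lbt}
Every block has nonnegative excess. A $2$-block of excess $0$ is a triangulated $2$-sphere. A normal $d$-block with $d\geq2$ satisfies
\begin{equation}\label{eq:links}
(d+1)\ex(K)=2(d-1)g(K)+\sum_{v}\ex(\lk(v))\,.
\end{equation}
\end{lemma}

\begin{proof}
By definition, $|\lk(v)|=\ex(\lk(v))+(d-1)\deg(v)-(d+1)(d-2)$. Summing over $v$, and using $\sum_v|\lk(v)|=(d+1)|K|$ and $\sum_v\deg(v)=2f_1$, gives~\eqref{eq:links}.

A $1$-block is a connected graph of minimum degree at least $2$. Its excess $|K|-f_0$ is therefore nonnegative, and vanishes only for a cycle. Nonnegativity in all dimensions follows by induction from~\eqref{eq:links} and Lemma~\ref{lem:split}. The latter then shows that blocks of excess $0$ are normal. So by~\eqref{eq:links}, a $2$-block of excess $0$ has $g=0$ and all of its links are cycles. It is thus a connected closed surface with Euler characteristic $f_0-(3f_0-6)+(2f_0-4)=2$.
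\end{proof}

\subsection{Irregular vertices via algebraic shifting}\label{sec:irregular}
From now on $d\geq3$. Given a graph $H$ on $m\geq d$ vertices, pick $\theta\in[0,1]$ uniformly and let $U$ contain each vertex independently with probability $\theta$. Define
\[
\kappa(H)=\E\comp(H[U])\,,\qquad \df(H)=\frac d{d+1}+\frac{m-d}{(d+1)(d+2)}-\kappa(H)\,.
\]
Adding edges does not decrease $\df(H)$. A $d$-clique has $\kappa=\frac d{d+1}$, and adding a vertex joined to a $d$-clique raises $\kappa$ by $\int_0^1\theta(1-\theta)^d\,d\theta=\frac1{(d+1)(d+2)}$. Hence $\df(H)=0$ for every $d$-tree.

Part (i) of the next lemma is Murai's bound~\cite{Murai}. Part (iii) is a quantitative form of a theorem of Burton, Datta, Singh and Spreer~\cite{BDSS}.

\begin{lemma}\label{lem:def}
Let $H$ be a graph on $m>d$ vertices.
\begin{enumerate}[(i)]
\item If $H$ is $d$-rigid then $\df(H)\geq0$.
\item If $H$ strictly contains a spanning $d$-tree then $\df(H)\geq(d+3)^{-3}$.
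\item If $d=3$ and $H$ is the graph of a triangulated $2$-sphere that is not stacked, then $\df(H)\geq1/70$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Theorem~\ref{thm:shift}(i), $\Delta(H)$ contains every edge that meets $[d]$, and these edges form a spanning $d$-tree. Given its size, $U$ is uniform, so Theorem~\ref{thm:shift}(ii) yields $\df(H)\geq\df(\Delta(H))\geq0$.

(ii) Let $xy$ be an extra edge, and take $d$ vertices separating $x$ from $y$ in the $d$-tree. If $U$ contains $x,y$ and none of these $d$ vertices, then adding $xy$ reduces the number of components. This event has probability $\int_0^1\theta^2(1-\theta)^d\,d\theta\geq(d+3)^{-3}$.

(iii) We use induction on $m$. If $H$ has a triangle that is not a face, then the sphere is a connected sum of two smaller spheres, with graphs $H_1,H_2$, which are not both stacked. We have $\kappa(H)=\kappa(H_1)+\kappa(H_2)-\kappa(K_3)$, so $\df(H)=\df(H_1)+\df(H_2)$, and we are done by (i) and induction.

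Otherwise all degrees are at least $4$, so $m\geq6$. The ends of each edge $xy$ have exactly two common neighbors $p,q$, and contracting $xy$ gives a $2$-sphere. Condition on $\theta$ and on $U'=U\setminus\{x,y\}$, and let $A_x,A_y$ be the sets of components of $H[U']$ adjacent to $x$ and to $y$. The conditional expected numbers of components for $H$ and for $H/xy$ differ by
\[
\theta(1-\theta)\big(2-|A_x|-|A_y|\big)+(\theta^2-\theta)\big(1-|A_x\cup A_y|\big)=\theta(1-\theta)\big(1-|A_x\cap A_y|\big)\,.
\]
Since $A_x\cap A_y\neq\emptyset$ whenever $p$ or $q$ lies in $U'$, we get
\[
\kappa(H)-\kappa(H/xy)\leq\int_0^1\theta(1-\theta)^3\,d\theta=\frac1{20}\,,
\]
that is, $\df(H)\geq\df(H/xy)$. So we may assume that every contraction is stacked. A stacked $2$-sphere on at least five vertices has two vertices of degree $3$. In $H/xy$ these can only be $p$ and $q$, which therefore have degree $4$ in $H$. As $xy$ was arbitrary, $H$ is $4$-regular, hence it is the graph of the octahedron. Its only disconnected induced subgraphs are the three antipodal pairs, so $\kappa(H)=\frac67+\frac3{105}$ and $\df(H)=\frac1{70}$.
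\end{proof}

Let $K$ be a normal $d$-block with graph $G$, and let $H_v$ be the subgraph of $G$ induced on the neighbors of $v$. Call $v$ \emph{regular} if $\lk(v)$ is a stacked sphere whose graph is all of $H_v$. We prove Theorem~\ref{thm:blocks} by induction on $d$, so for $d\geq4$ we may use its first part in dimension $d-1$.

\begin{lemma}\label{lem:irregular}
A normal $d$-block $K$ has at most $C\ex(K)$ irregular vertices.
\end{lemma}

\begin{proof}
Insert the vertices of $G$ in the order of independent uniform marks. When $v$ is inserted, its earlier neighbors form a set $U$ distributed as in the definition of $\kappa(H_v)$, and the number of components grows by at least $1-\comp(H_v[U])$. As $G$ is connected, $\sum_v\kappa(H_v)\geq f_0-1$. Consequently,
\begin{equation}\label{eq:sumdef}
\sum_v\df(H_v)\leq\frac{df_0}{d+1}+\frac{2f_1-df_0}{(d+1)(d+2)}-f_0+1=\frac{g(K)}{\binom{d+2}2}\leq\ex(K)\,,
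\end{equation}
where the last step uses~\eqref{eq:links}. Each $H_v$ is $d$-rigid by Theorem~\ref{thm:fog}, so all terms on the left are nonnegative.

By~\eqref{eq:links}, at most $(d+1)\ex(K)$ links have positive excess. Any other link is a stacked sphere if $d\geq4$, and a $2$-sphere if $d=3$. If $v$ has such a link and is irregular, then $\df(H_v)\geq(d+3)^{-3}$ by Lemma~\ref{lem:def}. Now apply~\eqref{eq:sumdef}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:blocks}}
Let $K$ be a normal $d$-block with graph $G$. Fix a facet $F_0$, and let $X$ consist of the vertices of $F_0$ and the irregular vertices. A clique of $G$ that is not contained in $X$ is a \emph{cell} if it has $d+2$ vertices, and a \emph{wall} if it has $d+1$. For $v\notin X$, the cells and walls containing $v$ correspond to the $d$-faces and $(d-1)$-faces of the stacked ball bounded by $\lk(v)$. Thus
\begin{equation}\label{eq:walls}
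\text{a wall lies in exactly one cell if it belongs to $K$, and in exactly two otherwise.}
\end{equation}
Let $M$ be the number of cells, and let $Q$ be the number of cells with exactly one vertex outside $X$. Let $N_0$ be the number of facets of $K$ contained in $X$. Finally, let $h$ and $J$ be the numbers of vertices and components of $G-X$.

\begin{claim}\label{clm:count}
$N_0+Q+(d-2)(M-h)\leq 2+\ex(K)+d(|X|-d-1)$.
\end{claim}

\begin{proof}
Let $P$ be the number of walls. Counting incidences between cells and walls with~\eqref{eq:walls} gives
\begin{equation}\label{eq:incid}
(d+2)M-Q=2P-(|K|-N_0)\,.
\end{equation}
List the facets, starting at $F_0$, so that each later one shares $d$ vertices with an earlier one. Order the vertices by placing $X$ first and the others by first appearance. For $v\notin X$, the earlier neighbors of $v$ induce a subgraph $H_v^-$ of the $d$-tree $H_v$, and $H_v^-$ contains a $d$-clique.

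Suppose that $H_v^-$ has $k$ cliques of size $d+1$. We show that it has at least $dk+1$ cliques of size $d$, which is clear for $k=0$. In the order in which the $d$-tree $H_v$ is built, the $k$ cliques have distinct last vertices. Each of them supplies the $d$ cliques of size $d$ that contain its last vertex, and the earliest one supplies one more when its last vertex is removed. Summing over $v\notin X$ gives $P\geq dM+h$.

Hence $|K|\geq N_0+Q+(d-2)M+2h$ by~\eqref{eq:incid}. To conclude, substitute $|K|=d(h+|X|-d-1)+2+\ex(K)$.
\end{proof}

\begin{claim}\label{clm:comp}
$M\geq h$ and $J\leq Q+M-h$.
\end{claim}

\begin{proof}
Let $A$ be the vertex set of a component of $G-X$. Let $\mathcal C_A$ be the set of cells that meet $A$, and let $X_A$ be the set of vertices of $X$ in these cells. The sets $\mathcal C_A$ partition the cells. The cells at a vertex of $A$ are connected through walls, and adjacent vertices of $A$ lie in a common cell. So $\mathcal C_A$ can be listed, starting from any member, with each later cell sharing a wall with an earlier one. Therefore
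\begin{equation}\label{eq:span}
|A|+|X_A|\leq|\mathcal C_A|+d+1\,.
\end{equation}

Take a cycle whose support is a circuit containing $F_0$ and a facet that meets $A$. Let $z_A$ be its restriction to the facets meeting $A$. By minimality $\partial z_A\neq0$, and all vertices of $\partial z_A$ lie in $X_A$. Hence $|X_A|\geq d+1$ and $|\mathcal C_A|\geq|A|$. This proves $M\geq h$, and shows that at most $M-h$ components have $|\mathcal C_A|>|A|$.

If $|\mathcal C_A|=|A|$, then $|X_A|=d+1$ and~\eqref{eq:span} is tight. So every cell in the list brings a new vertex, and every clique in the graph formed by these cells lies in one of them. The set $X_A$ is such a clique, since $\partial z_A$ is a nonzero multiple of its boundary. Thus $\mathcal C_A$ contains a cell counted by $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
(i) The inequality is Lemma~\ref{lem:lbt}. If $\ex(K)=0$, then $K$ is normal and all vertices are regular, so $X=F_0$ and $N_0=1$. As the vertices of $F_0$ are regular, $F_0$ lies in a cell, so $Q\geq1$. The two claims force $Q=1$, $M=h$ and $J=1$. Then~\eqref{eq:span} is tight, so the cells form a stacked $(d+1)$-ball, and by~\eqref{eq:walls} its boundary is $K$.

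For the other parts, let $K$ be a block on $[m]$ of excess at most $a$, where we may assume $a\leq m^{d+1}$. Apply the above to the normal block $\tilde K$ of Lemma~\ref{lem:split}, which has excess at most $a$ and at most $m+a/d$ vertices. By Lemma~\ref{lem:irregular} and the claims, there is an integer $b\leq C(a+1)$, depending only on $a$ and $d$, with
\[
|X|,\ N_0,\ Q,\ J\leq b\qquad\text{and}\qquad M\leq m+b\,.
\]

(iii) The link of a vertex outside $X$ is a sphere, so an $\F_2$-cycle in $\tilde K$ contains all or none of the facets at that vertex. The same then holds for the facets meeting a given component of $G-X$. So there are at most $2^{N_0+J}$ cycles.

(ii) The map $\pi$ is injective on edges' endpoints, hence on each cell. By~\eqref{eq:walls}, $\tilde K$ differs from the sum modulo $2$ of the boundaries of its cells in at most $N_0+Q$ simplices. So $K$ is determined by the images of the cells and a list of at most $2b$ simplices. There are $m^{O(b)}$ choices for this list and for $M,J$.

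In each $\mathcal C_A$ choose a root cell and a spanning tree for adjacency through walls. There are $m^{O(b)}$ choices for the images of the roots. No wall lies in three cells, so the shape of the forest is given by $(d+2)J$ trees, each $(d+1)$-ary, with $M-J$ internal nodes in total. The number of shapes is at most
\[
\alpha^{M-J}B(1/\alpha)^{(d+2)J}\leq\alpha^mm^{O(b)}\,.
\]
It remains to specify, for each non-root cell, the image of the vertex that is not in its parent. These images form a word over $[m]$ of length at most $m+b$. Every letter occurs in it, except possibly the images of $X$ and of the vertices of the roots. So all but $O(b)$ positions hold the first occurrence of a letter, and there are at most $m!\,m^{O(b)}$ such words.
\end{proof}

\subsection{Inner vertices of a general filling}
For Theorem~\ref{thm:2} we need a relative form of Lemma~\ref{lem:lbt}. All chains in this subsection are over $\F_2$. Note that $\Vol(z)$ is attained by a chain on $V(z)$, since any other vertex can be mapped to a vertex of $z$.

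\begin{lemma}\label{lem:relative}
Let $c$ be a $d$-chain containing no nonzero cycle, and let $I\subseteq V(c)\setminus V(\partial c)$. Then $|c|\geq\Vol(\partial c)+d|I|$.
\end{lemma}

\begin{proof}
We use induction on $|I|$, the case $I=\emptyset$ being trivial. Put $z=\partial c$. Every connected component of $c$ contains a vertex of $z$, so $c$ has an edge $uv$ with $u\in I$ and $v\notin I$. Let $\varphi$ be the chain map induced by $u\mapsto v$; it fixes $z$. Choose an inclusion-minimal $c_0\subseteq c$ with $\partial\varphi(c_0)=z$. By minimality, no simplex of $c_0$ contains $uv$, the map $\varphi$ is injective on $c_0$, and $\varphi(c_0)$ contains no nonzero cycle. Let $I'=I\setminus(V(c_0)\cup\{u\})$. Induction applied to $\varphi(c_0)$ gives
\[
|c_0|\geq\Vol(z)+d(|I|-|I'|-1)\,.
\]
It therefore suffices to show that $D=c\setminus c_0$ satisfies $|D|\geq d|I'|+d$.

We have $I'\subseteq V(D)$, and $\partial D=z+\partial c_0$ contains neither a vertex of $I'$ nor the edge $uv$. If $\Vol(\partial D)\geq d$ we are done by induction. Otherwise let $E$ be a chain on $V(\partial D)$ with $\partial E=\partial D$ and $|E|<d$. The link of $uv$ in $E$ is a $(d-2)$-cycle with fewer than $d$ facets, so no simplex of $E$ contains $uv$.

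Partition the disjoint union of $D$ and $E$ into pieces, each of which is a circuit or two copies of one simplex. Suppose a piece $\Gamma$ has $k$ members from $E$ and $d+1+j$ vertices outside $I'$. Then $1\leq k<d$ and $j\geq0$. By Lemma~\ref{lem:lbt}, which is trivially valid for a doubled simplex, the number of members of $\Gamma$ from $D$ is at least
\[
d\,|V(\Gamma)\cap I'|+(dj+2-k)\,.
\]
The last term is positive, because $j=0$ forces $k=1$. Some piece contains the edge $uv$, and this piece has $j\geq1$. If it has $j=1$ then $k\leq2$, since each member of $E$ misses $u$ or $v$. So for this piece $dj+2-k\geq d$, whether $j=1$ or $j\geq 2$. Summing over the pieces completes the proof.
\end{proof}

\section{Fillings that are not stacked}\label{sec:first}

Put $\epsilon=(\alpha n)^{-1/d}$ and $\ell=\frac1d\log n$. From now on we use the rescaled weights $\omega=w/\epsilon$. If $|S|=N$, then $\omega(S)$ has density
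\begin{equation}\label{eq:density}
\epsilon^Ne^{-\epsilon u}\frac{u^{N-1}}{(N-1)!}\,,\qquad\text{so}\qquad e^{-\epsilon x}\frac{(\epsilon x)^N}{N!}\leq\P(\omega(S)\leq x)\leq\frac{(\epsilon x)^N}{N!}\,.
\end{equation}
Fix a set of vertices $U\supseteq\bo$. Call $S\subseteq\binom{[n]}{d+1}$ \emph{anchored at $U$} if $S\cup\binom U{d+1}$ is a block over some field. If $S$ has $s$ vertices outside $U$, its \emph{surplus} is $k(S)=|S|-ds$.

\begin{lemma}\label{lem:first}
Fix $U$ and integers $k_0,A\geq1$. Uniformly in $0\leq x\leq A\log n$,
\[
\sum_{S}A^{k(S)}\,\P(\omega(S)\leq x)\leq(\log n)^{O(1)}\epsilon^{k_0}e^x\,,
\]
where the sum is over all $S$ anchored at $U$ with $k(S)\geq k_0$.
\end{lemma}

\begin{proof}
Here constants may also depend on $U,k_0,A$. Consider the sets with $s$ vertices outside $U$ and $N=ds+k$ simplices. The corresponding block has $s+|U|$ vertices and excess at most $k+C$, and it determines $S$ up to $C$ choices. By Theorem~\ref{thm:blocks}(ii) there are at most $(\alpha n)^s(N+1)^{Ck}$ such sets. By~\eqref{eq:density} they contribute at most
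\[
\big((N+1)^C\epsilon\big)^k\,\frac{x^N}{N!}\,.
\]
Summing over $k\geq k_0$ and $N\leq(\log n)^{3d}$ gives the required bound.

For larger $N$ we use only strong connectivity. In a graph of maximum degree $D$, a vertex lies in at most $(eD)^j$ connected sets of size $j$. So there are at most $\binom ns(CN)^N$ sets with the given parameters, and they contribute at most $\epsilon^k(C\log n)^N/s!$. Either $k\geq N/2$, or $s\geq N/(2d)$ and $s!\geq(N/C)^{N/(2d)}$. As $N>(\log n)^{3d}$, in both cases the contribution is at most $2^{-N}$ for large $n$. The sum of these terms is smaller than any fixed power of $\epsilon$.
\end{proof}

\begin{corollary}\label{cor:gap}
With high probability, every inclusion-minimal filling $S$ of $\bo$ that is not a stacked triangulation has $\omega(S)\geq2\ell-C\log\log n$.
\end{corollary}

\begin{proof}
Such an $S$ is anchored at $\bo$, and $k(S)=1+\ex(S\cup\{\bo\})\geq2$ by Theorem~\ref{thm:blocks}(i). Apply Lemma~\ref{lem:first} with $k_0=2$.
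\end{proof}

\section{The lightest stacked triangulation}\label{sec:stacked}

In this section and the next, a \emph{triangulation} is a stacked triangulation, of $\bo$ unless stated otherwise. Set $t=\ell+\frac32\log\log n-\log\beta$, and let $G_n(y)$ be the probability that no triangulation has $\omega(T)\leq t+y$.

\begin{theorem}\label{thm:law}
For every $y\in\R$ we have $G_n(y)\to\E\exp(-Ze^y)$.
\end{theorem}

\subsection{Two moments}
For $x\geq0$ let
\[
\mu(x)=\epsilon\sum_{s\geq0}\sC(s)\alpha^{-s}\frac{x^{ds+1}}{(ds+1)!}\,,
\]
and let $\mu(x)=0$ for $x<0$. By~\eqref{eq:density}, the $s$-th term bounds the expected number of triangulations with $s$ inner vertices and $\omega(T)\leq x$. It is asymptotic to this expectation when $s,x=O(\log n)$. A Poisson variable of large mean $x$ is concentrated at $x+O(\sqrt x)$, is below $x/2$ with exponentially small probability, and is asymptotically uniform modulo $d$. So~\eqref{eq:fuss} gives
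\begin{equation}\label{eq:mu}
\mu(x)\sim\frac\epsilon d\sqrt{\frac{d+1}{2\pi}}\,x^{-3/2}e^x\qquad\text{as }x\to\infty\,,
\end{equation}
and the terms with $|ds-x|>\lambda\sqrt x$ make up a fraction $O(\lambda^{-2})+o(1)$ of the sum. In particular $\mu(t+y)\to e^y$. Since $(1+x)/(1+x-u)\leq1+u$ for $0\leq u\leq x$, we also have
\begin{equation}\label{eq:decay}
\mu(x-u)\leq Ce^{-3u/4}\mu(x)\qquad\text{for }x\geq1,\ u\geq0\,.
\end{equation}

Let $x=(1+o(1))\ell$, so that $\epsilon e^x=n^{o(1)}$, and call $T$ \emph{light} if $\omega(T)\leq x$. Writing $s(T)$ for the number of inner vertices, the same termwise bound gives, for every fixed $R$,
\begin{equation}\label{eq:small}
\E\sum_{T\text{ light}}(1+s(T))\leq n^{o(1)}\,,\qquad\E\,\#\{T\text{ light}:s(T)\leq R\}\leq n^{-1/d+o(1)}\,.
\end{equation}

Two distinct triangulations are \emph{$r$-twins} if they arise from one triangulation with $r$ inner vertices by triangulating one of its facets $F$ in two ways, with disjoint sets of new vertices. One of the two ways may be trivial. When $r=0$ we have $F=\bo$, and the twins have no common facet.

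\begin{lemma}\label{lem:pairs}
The expected number of ordered pairs of distinct light triangulations that are not twins is at most $n^{-1/d+o(1)}$. The expected number that are $r$-twins is at most $C(r+1)(2/3)^{dr}\mu(x)^2$.
\end{lemma}

\begin{proof}
The triangulation $\{\bo\}$ is a twin of every other one. So let $T\neq T'$ be nontrivial, with $q$ common inner vertices, and put $P=T\cap T'$. The set $S=T\cup T'$ is anchored at $\bo$ over $\F_2$, with surplus $k(S)=2+dq-|P|$. By Lemma~\ref{lem:LP}, $k(S)\geq2$, and equality forces $P=T\setminus T_F=T'\setminus T'_{F'}$ for some nodes $F,F'$. Taking boundaries gives $F=F'$. The triangulation $P\cup\{F\}$ then has $q$ inner vertices, so $T,T'$ are $q$-twins.

Thus a light pair of non-twins has $k(S)\geq3$ and $\omega(S)\leq2x$. By Theorem~\ref{thm:blocks}(iii), each $S$ arises from at most $C^{k(S)}$ pairs. Lemma~\ref{lem:first} bounds the expected number of these pairs by $(\log n)^{O(1)}\epsilon^3e^{2x}=n^{-1/d+o(1)}$.

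The expected number of light $0$-twins is at most $\mu(x)^2$. For $r\geq1$ there are at most $(dr+1)(\alpha n)^r$ choices for the common part $P$, which has $dr$ facets. Conditioning on $\omega(P)$ and using~\eqref{eq:density} and~\eqref{eq:decay}, we obtain the bound
\[
(dr+1)\int_0^\infty\frac{u^{dr-1}}{(dr-1)!}\,\mu(x-u)^2\,du\leq C(r+1)(2/3)^{dr}\mu(x)^2\,.\qedhere
\]
\end{proof}

By the Bonferroni inequalities, the first moment and Lemma~\ref{lem:pairs} yield
\begin{equation}\label{eq:tail}
\limsup_{n\to\infty}\big|1-G_n(y)-e^y\big|\leq Ce^{2y}\qquad\text{for all }y\in\R\,.
\end{equation}

\subsection{Shells and a branching random walk}\label{sec:brw}
The first step in the construction of a nontrivial triangulation $T$ divides $\bo$ into $d+1$ \emph{sectors}. For a sector $F$, we call $\sigma=T\setminus T_F$ the \emph{shell} of $T$ with \emph{hole} $F$. A shell with $r$ vertices outside $\bo$ has $dr$ facets, and we call $r$ its \emph{order}. The number of unlabeled shells of order $r$ is $(d+1)D_r$, where $\sum_rD_r\xi^r=\xi B(\xi)^d$. Define a measure on $(0,\infty)$ by
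\[
\nu(du)=(d+1)\sum_{r\geq1}D_r\,\alpha^{-r}\frac{u^{dr-1}}{(dr-1)!}\,du\,,
\]
and let $\nu_R$ be the same sum restricted to $r\leq R$. For $\theta\geq1$, the integral $\int e^{-\theta u}\nu(du)$ equals $(d+1)\xi B(\xi)^d$ at $\xi=\theta^{-d}/\alpha$. As $B(1/\alpha)=(d+1)/d$, this gives
\begin{equation}\label{eq:laplace}
\int e^{-u}\nu(du)=1\,,\qquad\rho:=\int e^{-2u}\nu(du)<1\,.
\end{equation}

Consider the branching random walk, started from one particle at $0$, in which the displacements of the children of each particle form an independent Poisson process with intensity $\nu$. Let $Z_k$ be the sum of $e^{-u}$ over the positions $u$ in generation $k$; this is the additive martingale of Biggins~\cite{Biggins}. By~\eqref{eq:laplace}, $\E Z_k=1$ and $\E Z_{k+1}^2=1+\rho\,\E Z_k^2$. Hence $Z_k$ converges in $L^2$ to a limit $Z$ with $\E Z=1$.

Decomposing at the first generation gives $Z=\sum_ie^{-u_i}Z^{(i)}$, where the $Z^{(i)}$ are independent copies of $Z$. There are infinitely many children and $\P(Z=0)<1$, so $Z>0$ almost surely. By the exponential formula for Poisson processes and the finiteness of $\E Z^2$, the function $\Phi(y)=\E\exp(-Ze^y)$ satisfies
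\begin{equation}\label{eq:Phi}
\Phi(y)=\exp\Big(-\int\big(1-\Phi(y-u)\big)\nu(du)\Big)\,,\qquad0\leq e^y-\big(1-\Phi(y)\big)\leq Ce^{2y}\,.
\end{equation}
We next show that $G_n$ nearly satisfies the same equation.

\begin{lemma}\label{lem:rec}
Fix $y$ and $R$, and let $\tau_R=1-\int e^{-u}\nu_R(du)$. Then
\[
\Big|G_n(y)-\exp\Big(-\int\big(1-G_n(y-u)\big)\nu_R(du)\Big)\Big|\leq e^y\tau_R+o(1)\,.
\]
\end{lemma}

\begin{proof}
Take $x=t+y$. Call a triangulation \emph{large} if it has more than $2R$ inner vertices. A large triangulation has at most one shell of order at most $R$. For each labeled shell $\sigma$ of order at most $R$, let $A_\sigma$ be the event that $\sigma$ is a shell of a large light triangulation. By~\eqref{eq:density},
\begin{equation}\label{eq:intensity}
\sum_\sigma\P(\omega(\sigma)\in du)=\big(1-O(\epsilon\log n)\big)\,\nu_R(du)\qquad\text{on }[0,x]\,,
\end{equation}
and $\nu_R([0,x])=(\log n)^{O(1)}$.

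\smallskip\noindent\emph{Step 1: the probabilities of the events $A_\sigma$.}
Given $\omega(\sigma)=u$, the event $A_\sigma$ asks for a triangulation of the hole of weight at most $x-u$ that avoids the other vertices of $\sigma$ and is not among those with too few (at most $2R$) inner vertices to make the union large. Such a triangulation shares no facet with $\sigma$. By~\eqref{eq:small} and the symmetry between labels, the expected number of light triangulations of the hole that violate one of these two conditions is at most $n^{-1/d+o(1)}$. Therefore
\begin{equation}\label{eq:step1}
\sum_\sigma\P(A_\sigma)=\int\big(1-G_n(y-u)\big)\nu_R(du)+o(1)\,.
\end{equation}
In the same way, by Fatou's lemma, the expected number of large light triangulations with a shell of order at most $R$ is at least $e^y(1-\tau_R)-o(1)$. The expected number of all light triangulations is $e^y+o(1)$, so
\begin{equation}\label{eq:step2}
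0\leq\P\Big(\bigcap_\sigma A_\sigma^c\Big)-G_n(y)\leq e^y\tau_R+o(1)\,.
\end{equation}

\smallskip\noindent\emph{Step 2: approximate independence.}
The events $A_\sigma$ are decreasing in the weights. Any decreasing events $A_1,\ldots,A_k$ satisfy the well-known bound (cf.~\cite{Newman})
\begin{equation}\label{eq:cov}
0\leq\P\Big(\bigcap_iA_i^c\Big)-\prod_i\P(A_i^c)\leq\sum_{i<j}\Cov(\one_{A_i},\one_{A_j})\,.
\end{equation}
Indeed, with $E_j=\bigcup_{i<j}A_i$, both $\one_{E_j}$ and $\sum_{i<j}\one_{A_i}-\one_{E_j}$ are decreasing. Harris's inequality gives $0\leq\Cov(\one_{A_j},\one_{E_j})\leq\sum_{i<j}\Cov(\one_{A_j},\one_{A_i})$, and~\eqref{eq:cov} follows by induction.

By the van den Berg--Kesten inequality~\cite{BK,AGH}, the probability that $A_\sigma$ and $A_{\sigma'}$ are witnessed by triangulations with no common facet is at most $\P(A_\sigma)\P(A_{\sigma'})$. So the sum of the covariances is at most the expected number of pairs $T,T'$ of large light triangulations that share a facet and have different shells of order at most $R$. In such a pair $T\neq T'$, and by Lemma~\ref{lem:pairs} we may restrict attention to twins.

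Twins that share a facet agree outside a node $F$ lying in one sector. This sector cannot be the hole of both shells, or the shells would coincide. So one of the twins, say $T$, triangulates $F$ with at most $R$ inner vertices. Choosing $T'$, then its node $F$, and then $T_F$, which shares no facet with $T'$, we see from~\eqref{eq:small} that the expected number of such pairs is at most $n^{-1/d+o(1)}$.

Finally, $\max_\sigma\P(A_\sigma)\to0$ and $\sum_\sigma\P(A_\sigma)\leq\mu(x)=O(1)$. Hence~\eqref{eq:cov} gives $\P(\bigcap_\sigma A_\sigma^c)=\exp(-\sum_\sigma\P(A_\sigma))+o(1)$. Combining this with~\eqref{eq:step1} and~\eqref{eq:step2} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Let $\eta(y)=\limsup_n|G_n(y)-\Phi(y)|$. By~\eqref{eq:tail} and~\eqref{eq:Phi}, $\eta(y)\leq Ce^{2y}$ for all $y$. Replacing $\nu$ by $\nu_R$ in~\eqref{eq:Phi} changes the exponential by at most $e^y\tau_R$. For fixed $y$, both $1-G_n(y-u)$ and $1-\Phi(y-u)$ are $O(e^{-3u/4})$ by~\eqref{eq:decay} and~\eqref{eq:Phi}, and this bound is $\nu_R$-integrable. So Lemma~\ref{lem:rec} and the reverse Fatou lemma give
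\[
\eta(y)\leq\int\eta(y-u)\,\nu(du)+2e^y\tau_R\,.
\]
By~\eqref{eq:laplace}, $\tau_R\to0$ as $R\to\infty$, so the last term may be dropped. Iterating, $\eta(y)\leq C\rho^ke^{2y}$ for every $k$, and therefore $\eta=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}
Since $0<Z<\infty$ almost surely, Theorem~\ref{thm:law} shows that the lightest triangulation has rescaled weight $t+O_{\textsc p}(1)$. An optimal filling is inclusion-minimal, so by Corollary~\ref{cor:gap} it equals this triangulation with high probability. This proves part (i) and the first assertion of part (ii).

For fixed $y$ and $\lambda$, put $x=t+y$. By the estimate following~\eqref{eq:mu}, the probability that some light triangulation has $|ds(T)-x|>\lambda\sqrt x$ is $O(e^y\lambda^{-2})+o(1)$. Choosing first $y$ and then $\lambda$ large shows that the optimum has $\ell/d+O_{\textsc p}(\sqrt\ell)$ vertices.
\qed

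\section{General cycles}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
We begin with the upper bound. Take $x=\ell+6\log\log n$ and $h=\lfloor x/(2d)\rfloor$. Call a triangulation \emph{balanced} if two of its sectors have $h$ inner vertices each and the others are not subdivided. It has $N=d(2h+1)+1=x+O(1)$ facets. By~\eqref{eq:fuss}, \eqref{eq:density} and Stirling's formula, the expected number $\lambda$ of light balanced triangulations satisfies
\[
\lambda\geq(1-o(1))\,\sC(h)^2n^{2h+1}\frac{(\epsilon x)^N}{N!}\geq\frac{\epsilon e^x}{Cx^{7/2}}\geq(\log n)^2
\]
for large $n$. Balanced twins that share a facet agree outside one sector, so they are $r$-twins with $r\geq h$. By Lemma~\ref{lem:pairs}, the expected number $\Lambda$ of ordered pairs of distinct light balanced triangulations that share a facet is $o(1)$.

The events $\{\omega(T)\leq x\}$ are decreasing, and two of them are independent if the triangulations share no facet. Janson's inequality for general monotone events~\cite{RW} bounds the probability that none of them occurs by $\exp(-\lambda+\Lambda/2)=o(n^{-d-1})$. So with high probability every simplex in $\binom{[n]}{d+1}$ has a light triangulation. Given any cycle $z$, adding modulo $2$ the light triangulations of the simplices in a smallest chain with boundary $z$ gives $W_n(z)\leq\Vol(z)\,\epsilon x$.

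For the lower bound, fix $z\neq0$ and a set $U\supseteq\bo\cup V(z)$ with $|U|\geq d+2$. Let $c$ be an inclusion-minimal chain with boundary $z$, so $c$ contains no nonzero cycle. We claim that $c$ is anchored at $U$. The complex $\binom U{d+1}$ is a block, since two simplices sharing $d$ vertices lie in the boundary of a $(d+1)$-simplex. Let $c'\subseteq\binom U{d+1}$ be a chain with boundary $z$. Every simplex of $c$ that is not contained in $U$ lies in the cycle $c+c'$, and hence in a circuit inside $c\cup c'$. This circuit is not contained in $c$, so it meets $\binom U{d+1}$, which proves the claim.

By Lemma~\ref{lem:relative}, $k(c)\geq\Vol(z)$. Lemma~\ref{lem:first} with $k_0=\Vol(z)$ now shows that, with high probability, every such $c$ has $\omega(c)\geq\Vol(z)\,\ell-O(\log\log n)$. Together with the upper bound and Theorem~\ref{thm:1}, this gives $W_n(z)/W_n\to\Vol(z)$ in probability.
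\end{proof}

\end{document}
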